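\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\E{\mathbb E}
\def\OO{\mathcal O}\def\NN{\mathcal N}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fp{\mathfrak p}

\begin{document}
\title{On Poisson spacing of values of binary quadratic forms at integer points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the values of $x^2+\alpha y^2$ at positive integer points have Poisson local statistics along a sequence of energies, as predicted by Berry and Tabor, whenever $|\alpha-a/q|<\exp(-q^\tau)$ infinitely often for some $\tau>1/\log 2$. The same conclusion holds for a residual set of all positive definite binary forms. The method is based on viewing the lattice points on a circle as subset sums of the angles of prime ideals, and applying the Littlewood--Offord inequality.
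\end{abstract}

\section{Introduction}

Consider a positive definite binary quadratic form $Q$ with real coefficients. Up to a scalar, its values at integer points are the Laplace eigenvalues of a flat torus. If $Q(x,y)=x^2+\alpha y^2$, the values with $x,y\geq1$ are the Dirichlet eigenvalues of a rectangle. Berry and Tabor \cite{BT} predicted that for generic $Q$ these numbers are spaced like the points of a Poisson process. In this paper we establish the full Poisson law, along a sequence of energies, for all $\alpha$ in an explicit residual set.

Let $\lambda_1\leq\lambda_2\leq\cdots$ be a sequence with $\lambda_j\sim j$, and let $X_i\to\infty$. We call the sequence {\it Poissonian along} $\{X_i\}$ if the following holds for any disjoint bounded intervals $B_1,\dots,B_k$: when $x$ is uniformly distributed in $[0,X_i]$, the numbers $\#\{j\mid\lambda_j\in x+B_l\}$ converge jointly in law to independent Poisson variables with means $|B_l|$.

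\begin{theorem}\label{main}
Let $\alpha>0$ be irrational. Suppose that for some $\tau>1/\log2=1.44\ldots$ there are reduced fractions $a_i/q_i$ with $q_i\to\infty$ and
\begin{equation}\label{approx}
|\alpha-a_i/q_i|<\exp(-q_i^\tau).
\end{equation}
Put $\delta_i=|q_i\alpha-a_i|$. Let $\lambda_1<\lambda_2<\cdots$ be the numbers $\frac{\pi}{4\sqrt\alpha}(x^2+\alpha y^2)$, where $x,y$ are positive integers.

i) The sequence $\{\lambda_j\}$ is Poissonian along a sequence of the form $X_i=\delta_i^{-1}(\log\delta_i^{-1})^{\log2+o(1)}$. In particular, for every $w>0$,
\begin{equation}\label{gaps}
\frac1{X_i}\#\{j\mid\lambda_j\leq X_i,\ \lambda_{j+1}-\lambda_j>w\}\longrightarrow e^{-w}.
\end{equation}

ii) If instead $X_i=\delta_i^{-1}(\log\delta_i^{-1})^{\sigma}$ with $\sigma<\log2$ fixed, then the left side of (\ref{gaps}) tends to $0$ for every $w>0$.
\end{theorem}

Condition (\ref{approx}) holds if, in the continued fraction of $\alpha$, infinitely many convergents $a/q$ are followed by a partial quotient exceeding $\exp(q^\tau)$. Such $\alpha$ form a residual set. We deduce the theorem from a result on small perturbations of arbitrary integral forms, Theorem~\ref{near}. That result also shows that the values of a Baire generic positive definite form are Poissonian along a sequence; see Corollary~\ref{tori}.

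\begin{remark}
{\rm For indefinite binary forms, Choudhuri and Dani \cite{CD} estimate the number of small values in terms of the large partial quotients of the slopes. For definite forms, earlier work concerns mainly correlations of low order. Sarnak \cite{S} proved that the pair correlation is Poissonian for almost every form, and Eskin, Margulis and Mozes \cite{EMM} proved it under a Diophantine condition; see \cite{KMW} for three variables. Aistleitner, Blomer and Radziwi\l\l\ \cite{ABR} computed the triple correlation on average. Correlations of bounded order do not determine the law of the gaps. The Poisson limit theorems of Sinai and Major \cite{Si,Ma} concern rough random curves in place of ellipses. To our knowledge (\ref{gaps}) was not known for any binary form, along any sequence. The closest analogue is the theorem of Rudnick, Sarnak and Zaharescu \cite{RSZ} that $\alpha n^2$ mod $1$ is Poissonian along a sequence for certain well approximable $\alpha$. Their proof uses curves over finite fields.}
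\end{remark}

\begin{remark}
{\rm The Berry--Tabor conjecture asks for the Poisson law at all large energies, for almost every form. We do not prove this. The numbers satisfying (\ref{approx}) form a null set, and by (ii) the passage to a subsequence is unavoidable for them. The clustering in (ii) is that of a rational rectangle (cf.\ \cite{CK}), and the theorem locates the energy at which it gives way to the Poisson law.}
\end{remark}

\begin{remark}
{\rm The idea of the proof is as follows. Near an integral form, a thin elliptic annulus cuts across many circles of integer norm. The lattice points on one circle are obtained from each other by conjugating prime factors, so their angles are subset sums. We show that these are equidistributed against any given test function, with a probability of failure smaller than any power of $\log N$, where $N$ is the size of the norms. This allows a union bound over the angles of the large prime factors of the neighbouring norms, about which we know nothing. Distinct circles then behave independently, and their superposition is Poisson.

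The use of random subset sums in such questions goes back to Erd\H os and R\'enyi \cite{ER}. The angles on a single circle were studied by Erd\H os and Hall \cite{EH}. The threshold $(\log N)^{\log2}$ also appears, for the same reason, in the work of Green and Soundararajan \cite{GS}.}
\end{remark}

\section{A correspondence, and some counting}

In \S\S2--4 we fix $0<\gamma<\log2$, let $N\to\infty$, and put
$$\eta=(\log2-\gamma)/5,\qquad L=\log N,\qquad P=\exp(L^\eta).$$
Let $\Lambda\subset\C$ be a lattice on which $|v|^2$ is a primitive integral form of discriminant $-D$, where $4<D\leq L^{2\gamma}$. All estimates are uniform in $\Lambda$. The covolume of $\Lambda$ is $\Delta=\sqrt D/2$, and we put $s=\sqrt D/\pi$. By a {\it point} we mean a pair $\pm v$ of nonzero vectors of $\Lambda$. Its {\it norm} is $|v|^2$ and its {\it angle} is $\theta_v=\frac1\pi\arg v\in\R/\Z$. The number of points of norm $n$ is denoted by $r(n)$; its mean value is $1/s$.

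Let $\OO\subset\C$ be the order of discriminant $-D$, let $h$ be its class number, and let $\chi=(\frac{-D}{\cdot})$. We refer to \cite[\S7]{C} for the basic facts. Ideals are always assumed invertible. The number $R(n)$ of integral ideals of norm $n$ is multiplicative. A prime $p$ is {\it split} if $\chi(p)=1$; there are then two ideals $\fp,\bar\fp$ of norm $p$.

Let $G$ be the set of lattices $z\fa$, where $\fa$ is a fractional ideal, $z\in\C$ and $|z|^2{\rm N}\fa=1$. It is a compact abelian group under multiplication of lattices, and we write it additively. Its identity component is $G^0=\{e^{\pi i\theta}\OO\}$, which we identify with $\R/\Z$, and $G/G^0$ is the class group. An {\it arc} is a translate of an arc of $G^0$. Let $\mu$ be the Haar probability measure on $G$. The subgroup $2G$ contains $G^0$; let $h'$ be its number of components. By Siegel's theorem and genus theory, $h$ and $h'$ are both $sL^{o(1)}$.

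Put $[\fa]=({\rm N}\fa)^{-1/2}\fa\in G$, so that $[\bar\fa]=-[\fa]$. We have $\Lambda\in G$. The map $\pm v\mapsto\fa_v=v\bar\Lambda$ is a bijection from the points of norm $n$ to the integral ideals $\fa$ of norm $n$ with $[\fa]+\Lambda\in G^0$, and
\begin{equation}\label{corr}
[\fa_v]+\Lambda=\theta_v .
\end{equation}

We use the following standard form of the prime ideal theorem.

\begin{proposition}\label{primes}
Let $A$ be fixed and $x\to\infty$. Uniformly for $D\leq(\log x)^A$ and for arcs $U\subset G$ of length at least $(\log x)^{-A}$, the number of split prime ideals with ${\rm N}\fp\leq x$ and $[\fp]\in U$ is $(1+o(1))\mu(U)x/\log x$.
\end{proposition}

\proof A nontrivial character of $G$ gives a nontrivial Hecke character of $\mathbb Q(\sqrt{-D})$, of modulus the conductor of $\OO$ and of infinity type $(z/|z|)^{2m}$ for some $m$. If it is real then it is a genus character, its $L$-function is a product of two Dirichlet $L$-functions, and Siegel's bound applies. The classical zero-free region therefore shows that its sum over ${\rm N}\fp\leq x$ is $O(x\exp(-c\sqrt{\log x}))$, as long as $D$ and $|m|$ are bounded by a fixed power of $\log x$ (see \cite[Theorems 5.13 and 5.35]{IK}). It remains to approximate $1_U$ from above and below by trigonometric polynomials. \qed

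\medskip
We also need two elementary facts about a planar lattice $\Gamma$. Let $C$ be a convex body symmetric about $0$, and let $K$ be the largest number for which $K^{-1}C$ contains a nonzero $z\in\Gamma$. Then a convex set $E$ contained in a translate of $2C$ satisfies
\begin{equation}\label{convex}
\#(E\cap\Gamma)={\rm area}(E)/{\rm covol}(\Gamma)+O(1+K).
\end{equation}
Indeed, by Minkowski's theorem $E$ meets $O(1+K)$ lattice lines parallel to $z$, and the lengths of the chords form a concave function bounded by $4K|z|$. Secondly, $C$ contains $O(1+{\rm area}(C)/{\rm covol}(\Gamma))$ primitive vectors, as one sees by considering separately the case in which $C\cap\Gamma$ lies on a line.

\begin{proposition}\label{pairs}
For $1\leq t\leq L$,
$$\sum_{n\leq2N}\ \sum_{0<n'-n\leq t}r(n)r(n')\leq(1+o(1))\frac{2Nt}{s^2}+O\Big(\frac Ns\big(\log L+\sqrt{t/s}\,\big)\Big).$$
\end{proposition}

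\proof Put $M=2N$. Four times the sum is at most the number of $v,w\in\Lambda$ with $|v|^2\leq M$ and $0<2\langle v,w\rangle+|w|^2\leq t$. Write $w=dw_0$ with $w_0$ primitive. Then $d\leq t$, since $d$ divides $2\langle v,w\rangle+|w|^2$, and $|w|\leq3\sqrt M$. We consider only such $w$.

For given $w$, the vector $v$ lies in a convex set $E_w$ of width $t/(2|w|)$, on which $|v+w/2|^2\leq M+t-|w|^2/4$. Its area is thus at most $t|w|^{-1}(M+t-|w|^2/4)_+^{1/2}$. This is a decreasing function of $|w|$ with integral $\pi^2t(M+t)$ over the plane. By partial summation $\sum_w{\rm area}(E_w)/\Delta\leq(1+o(1))\pi^2Mt/\Delta^2$, which gives the main term.

Apply (\ref{convex}) to $E_w$ with $C=\{z\mid|z|\leq\sqrt M,\ |\langle z,w\rangle|\leq t\}$. The error is $O(1+K_w)$, say, where $K_w\leq\sqrt M$. If $K_w\geq K\geq1$, there is a primitive $z$ with
$$|z|\leq a=\sqrt M/K,\qquad|w_0|\leq b=3\sqrt M/d,\qquad|\langle z,w_0\rangle|\leq c=t/(Kd).$$
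We count these primitive pairs by fixing the vector with the smaller bound and applying the second fact above. That fact also gives $\sum1/|z|\ll1+a/\Delta$, the sum being over primitive $z$ with $|z|\leq a$. So the number of pairs is
$$\ll1+\min(a,b)^2/\Delta+abc/\Delta^2+\max(a,b)\,c.$$
Summing over $d\leq t$ we get
$$\#\{w\mid K_w\geq K\}\ll\frac M\Delta\Big(\min\Big(\frac1K,\frac t{K^2}\Big)+\frac t{\Delta K^2}\Big)+\frac{\sqrt M\,t^2}K.$$
The left side is also $O(M/\Delta)$. Summing over dyadic $K$ gives $\sum_w(1+K_w)\ll\frac M\Delta(\log L+\sqrt{t/\Delta})$, as required. \qed

\section{Subset sums and points on circles}

The following estimate is the basis of the paper. What matters is that the saving in (ii) is an arbitrarily large power of $\varrho$ when $m$ is large.

\begin{proposition}\label{cube}
Let $\phi_1,\dots,\phi_j$ be independent and uniformly distributed on $2G$, and suppose that $\varrho=2^j/h'\geq1$. Let $\Psi:2G\to[-1,1]$ be measurable and vanish outside one component, and put
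$$\Sigma=\sum_{S\subset\{1,\dots,j\}}\Psi\Big(\sum_{i\in S}\phi_i\Big).$$
Then for every even $m$:

i) $\E\,\Sigma^m\leq2^{2^m}\varrho^m$;

ii) if $\Psi$ has mean zero, then $\E\,\Sigma^m\leq2^{2^m}\varrho^{m-\frac12\log_2m}$.
\end{proposition}

\proof We have $\E\,\Sigma^m=\sum_A\E\prod_{l=1}^m\Psi((A\phi)_l)$, where $A$ runs over the $m\times j$ matrices with entries $0$ and $1$. Given $A$, let $V\subset\{0,1\}^m$ be the set of its columns, and let $b$ be the number of its invariant factors that are equal to $1$.

The image of $A\phi$ in $(2G/G^0)^m$ is uniformly distributed on a subgroup of order at least $h'^{\,b}$. Hence the term corresponding to $A$ is at most $h'^{-b}$ in absolute value. Modulo a suitable prime, $A$ has rank $b$. A subspace of dimension $b$ projects injectively to some $b$ coordinates, so $\#V\leq2^b$. The matrices with a given $V$ therefore contribute at most
$$(\#V)^j\,h'^{-\log_2\#V}=\varrho^{\log_2\#V}.$$
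This proves (i).

Now let $\Psi$ have mean zero. Suppose that row $l$ of $A$ is not in the rational span of the other rows. Then there is $z\in\Z^j$ such that the only nonzero entry of $Az$ is the $l$-th. Replacing $\phi$ by $\phi+z\theta$ and averaging over $\theta\in G^0$, we see that the term vanishes. For the remaining matrices, every row occurs in some linear relation among the rows. A generic combination of these relations has all its coefficients $c_1,\dots,c_m$ nonzero, and every element of $V$ satisfies $\sum c_lx_l=0$. By Erd\H os's form of the Littlewood--Offord inequality \cite{E}, such an equation has at most $\binom m{m/2}\leq2^m/\sqrt m$ solutions in $\{0,1\}^m$. This proves (ii). \qed

\medskip
Let $\mathcal E$ be the set of products $e$ of $j=j(e)$ distinct split primes from $(P,2N]$, where $(1-2\eta)\log L\leq j\leq2\log L$. Put $\varrho_e=2^j/h'$. By the choice of $\eta$ we have $\varrho_e\geq L^\eta$ for large $N$. A function $\Psi$ on $\R/\Z=G^0$ is extended by zero to $G$, and we define
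$$\Sigma_e(\Psi)=\sup_{g\in G}\Big|\sum_{{\rm N}\fb=e}\Psi(g+[\fb])\Big|.$$
If $e\mid n$ and $(e,n/e)=1$, the ideals of norm $n$ are the products of those of norm $e$ and those of norm $n/e$. So (\ref{corr}) gives
\begin{equation}\label{circle}
\Big|\sum_{|v|^2=n}\Psi(\theta_v)\Big|\leq\frac{R(n)}{h'}\cdot\frac{\Sigma_e(\Psi)}{\varrho_e},
\end{equation}
where the sum is over points.

\begin{corollary}\label{bad}
Let $A>0$ be given.

i) For every $c>0$, the sum of $1/e$ over the $e\in\mathcal E$ with $\Sigma_e(1)>L^c\varrho_e$ is $O(L^{-A})$.

ii) There is $c\in(0,1)$ such that, uniformly for $\Psi:\R/\Z\to[-1,1]$ with mean zero and Lipschitz constant at most $L^2$, the sum of $1/e$ over the $e\in\mathcal E$ with $\Sigma_e(\Psi)>L^{-c}\varrho_e$ is $O(L^{-A})$.
\end{corollary}

\proof If $e={\rm N}(\fp_1\cdots\fp_j)$, then after shifting $g$ we have
$$\Sigma_e(\Psi)=\sup_g\Big|\sum_S\Psi\Big(g+\sum_{i\in S}2[\fp_i]\Big)\Big|.$$
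Divide $G$ into at most $L^{12}$ equal arcs of length about $L^{-10}$, which we call {\it cells}, and choose one element in each. Moving $g$ and the $[\fp_i]$ within their cells changes the sum by $O(L^{-6})$. This is less than half of either threshold. By Proposition~\ref{primes}, for each cell $U$ the sum of $1/{\rm N}\fp$ over split $\fp$ with $P<{\rm N}\fp\leq2N$ and $[\fp]\in U$ is at most $C\mu(U)\log L$, with $C$ absolute. The sum to be estimated is therefore at most
$$\sum_j\frac{(C\log L)^j}{j!}\,L^{12}\,\varpi\leq L^{C+12}\varpi.$$
Here $\varpi$ is an upper bound for the probability that $|\Sigma|$ exceeds half the threshold, where $\Sigma$ is formed as in Proposition~\ref{cube} from a translate of $\Psi$.

In case (i), Markov's inequality gives $\varpi\ll_mL^{-cm}$, and we take $m$ large. In case (ii) it gives $\varpi\ll_mL^{cm-\frac\eta2\log_2m}$, and we take $m$ large and $c=1/m$. \qed

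\medskip
We next describe the norms of typical points. The {\it $z$-smooth part} of an integer is its largest divisor with no prime factor above $z$.

\begin{proposition}\label{typical}
There is a decreasing function $\kappa_0=\kappa_0(N)\geq(\log L)^{-1/2}$, tending to $0$ and depending only on $\gamma$, and a set $\NN\subset[1,2N]$ of norms of points with $\sum_{n\in\NN}r(n)\sim2N/s$, such that for $n\in\NN$:

i) the prime factors of $n$ above $P$ are split and divide $n$ only once, and their number lies between $(1-\frac32\eta)\log L$ and $2\log L$;

ii) the $P$-smooth part of $n$ is at most $\exp(L^{2\eta})$;

iii) $R(n)=L^{\log2+o(1)}$, and $r(n)\leq r_0:=L^{\log2+\kappa_0/2}/s$.

\noindent Moreover $\#\NN\leq NL^{-\log2+o(1)}$. For $10\leq u\leq\log L$, let $\NN(u)$ consist of the $n\in\NN$ whose $N^{1/u}$-smooth part is at most $N^{1/\sqrt u}$. Then $\sum_{n\in\NN\setminus\NN(u)}r(n)\ll N/(s\sqrt u)$.
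\end{proposition}

\proof Let $n$ be the norm of a point chosen uniformly among those of norm at most $2N$. By (\ref{convex}), the probability that $m\mid n$ is $f(m)+O(mLN^{-1/2})$, where $f$ is multiplicative and
$$f(p)=\frac{1+\chi(p)}p+O(p^{-2}),\qquad f(p^2)\leq3p^{-2}\ \ (p\nmid D),\qquad f(p^\nu)\leq2p^{-\lceil\nu/2\rceil}.$$
For the last bound, write the form as $ax^2+bxy+cy^2$ with $p\nmid a$. Two roots $x,x'$ modulo $p^\nu$ with the same $y$ satisfy $p^\nu\mid(x-x')(a(x+x')+by)$, so $p^{\lceil\nu/2\rceil}$ divides one of the two factors.

If $p^2\mid n$ with $p>N^{1/100}$, the point lies in $\fb\Lambda$ for one of at most three ideals $\fb$ of norm $p^2$. There are $O(N/(sp^2)+\sqrt N/p)$ such points, so this happens for some $p$ with probability $o(1)$. The bound for $f(p^\nu)$ likewise lets us discard the case in which a power $p^\nu>N^{1/10}$ of a smaller prime divides $n$. Let $n^*$ be the product of the $p^\nu\|n$ with $\nu\geq2$ or $p\mid D$. On the remaining points, $\log n^*$ has mean $\ll1+\sum_{p\mid D}(\log p)/p\ll\log\log L$. We may thus require $\log n^*\leq(\log\log L)^2$. The primes dividing $n/n^*$ are split.

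By the Siegel--Walfisz theorem, the sum of $\chi(p)/p$ over $\exp(L^{\eta'})<p\leq N^{1/10}$ is bounded for each fixed $\eta'>0$. Hence the sum of $f(p)$ over $p\leq N^{1/10}$ is $(1+o(1))\log L$, and over $P<p\leq N^{1/10}$ it is $(1-\eta+o(1))\log L$. In each of these ranges the number of primes dividing $n$ has variance $O(\log L)$, and $n$ has $O(1)$ larger prime factors. So with probability $1-o(1)$, (i) holds and $n$ has $(1+o(1))\log L$ prime factors. As $1\leq R(n^*)\leq(n^*)^2$, we then have $R(n)=L^{\log2+o(1)}$. The number of ideals of norm at most $2N$ is $O(hN/s)$, and this gives the bound for $\#\NN$.

For $2\leq z\leq N^{1/10}$, the sum of $\log p$ over the $p\leq z$ dividing $n$ has mean $O(\log z)$. Markov's inequality now gives (ii) and the assertion about $\NN(u)$.

Finally let $e$ be the product of the primes in (i), and fix $c>0$. By (\ref{circle}) and Corollary~\ref{bad}(i), we have $r(n)\leq L^cR(n)/h'$ for all but $O(NL^{-3})$ of the retained integers $n$. The exceptions carry $O(NL^{-2})=o(N/s)$ points. Letting $c\to0$ slowly, we obtain $\kappa_0$. \qed

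\medskip
The set $\NN$ does not change when $\Lambda$ is rotated. We write $\|\cdot\|$ for the distance to the nearest integer.

\begin{proposition}\label{twins}
Let $L^{-2}\leq\beta\leq\frac14$. The number of points $v$ with norm in $\NN$ for which there is another point $v'$ of the same norm with $\|\theta_v-\theta_{v'}\|\leq\beta$ is $O(\beta r_0(\log L)N/s)$.
\end{proposition}

\proof Suppose first that $\fa_v=\fp\fc$ and $\fa_{v'}=\bar\fp\fc'$ for a split prime ideal with ${\rm N}\fp>P$. Then $\theta_v-\theta_{v'}=2[\fp]+[\fc]-[\fc']$. Fix an ideal $\fc$ that occurs in this way. By (\ref{corr}) it determines the components containing $[\fp]$ and $[\fc']$. There are at most $r_0$ possible $\fc'$, because for one occurring $\fp$ the ideals $\bar\fp\fc'$ give distinct points with the same norm in $\NN$. Each $\fc'$ confines $[\fp]$ to two arcs of length $\beta$. By Proposition~\ref{primes}, the occurring $\fp$ form a proportion $O(\beta r_0)$ of all split $\fp$ in the given component with ${\rm N}\fp\leq2N/{\rm N}\fc$. Each of the latter gives, together with $\fc$, a point of norm at most $2N$ and a prime factor of its ideal. On average a point has $O(\log L)$ such factors. Summing over $\fc$ gives the stated bound in this case.

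Otherwise $\fa_v$ and $\fa_{v'}$ have the same factors above all primes $p>P$. Put $\zeta=v'/v$, with the sign chosen so that $0<|\arg\zeta|\leq\pi\beta$. Then $n_0\zeta\in\OO$, where $n_0$ is the $P$-smooth part of $|v|^2$. So the index $m$ of $\Lambda\cap\zeta^{-1}\Lambda$ in $\Lambda$ is at most $n_0^2\leq\exp(2L^{2\eta})$. Each $\zeta$ accounts for $O(N/(sm))$ points $v$, and it suffices to bound $\sum_\zeta1/m$.

Since $m\zeta\Lambda\subset\Lambda$, we have $m\zeta=(a+b\sqrt{-D})/2$ with $a,b\in\Z$. The positive integers $2m-a$ and $2m+a$ have product $Db^2$ and ratio $O(\beta^2)$. Write them as $gdi^2$ and $gd'i'^2$, where $g$ is their greatest common divisor and $d,d'$ are squarefree. Then $dd'\mid D$ and $i\ll\beta i'\sqrt{d'/d}$. Therefore
$$\sum_\zeta\frac1m\ll\sum_{d,d'}\ \sum_{g,i'\leq4\exp(2L^{2\eta})}\frac\beta{gi'\sqrt{dd'}}\leq\beta L^{4\eta+o(1)}.$$
As $r_0\geq L^{5\eta}$, this completes the proof. \qed

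\section{Values of nearly integral quadratic forms}

For $\epsilon>0$ consider the form on $\Lambda$ given by
$$Q_\epsilon(v)=|v|^2+\epsilon\,{\rm Re}\,v^2=|v|^2(1+\epsilon\cos2\pi\theta_v).$$
We work along a sequence of triples $(\Lambda,\epsilon,N)$, and define $H$ and $\kappa$ by
$$H=\epsilon N=L^{\log2+\kappa}.$$
Let $\Theta$ be either $(0,\frac12)$ or $\R/\Z$. The values of $Q_\epsilon$ at the points with angle in $\Theta$ have mean spacing asymptotic to $s/|\Theta|$. Until the statement of Theorem~\ref{near} we assume that
\begin{equation}\label{range}
\kappa\geq\kappa_0(N)\quad\mbox{and}\quad\kappa\to0.
\end{equation}
Then $r_0s/H\leq L^{-\kappa_0/2}$, which tends to $0$ faster than any power of $1/\log L$.

Fix a finite union $B$ of bounded intervals and a small $\rho>0$. Put $t=\lfloor H/\log L\rfloor$. A {\it block} is an interval $I=(x_0,x_0+t]\subset[\rho N,N]$ with $x_0\in t\Z$. We say that $n$ is {\it near} $I$ if $|n-x_0|\leq(1-\rho)\epsilon x_0$. For such $n$ and for $x\in I$ let
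$$J_n(x)=\{\theta\in\Theta\mid n(1+\epsilon\cos2\pi\theta)\in x+sB\}.$$
This set stays at a fixed positive distance from $0$ and $\frac12$, and
\begin{equation}\label{length}
|J_n(x)|=(1+o(1))\frac{s\,|\Theta|\,|B|}{\pi\sqrt{\epsilon^2x_0^2-(n-x_0)^2}}.
\end{equation}
Let $Z_n(x)$ be the number of points of norm $n$ with angle in $J_n(x)$. Put $Z_n'=\min(Z_n,1)$ and $Y_n(x)=r(n)|J_n(x)|$. The next proposition expresses the independence of distinct circles.

\begin{proposition}\label{indep}
Fix $k\geq1$ and $u\geq\max(10,4k^2)$. There is $c>0$ such that, for all but $o(N/t)$ blocks $I$,
$$\Big|\int_I(Z_{n_1}-Y_{n_1})Z'_{n_2}\cdots Z'_{n_k}\,dx\Big|\leq tL^{-c}$$
for all distinct $n_1,\dots,n_k\in\NN(u)$ near $I$.
\end{proposition}

\proof Write $n=n_1$, $n_i=n+b_i$ and $F=Z'_{n_2}\cdots Z'_{n_k}$. Define
$$\Psi(\theta)=\frac1s\int_I1_{J_n(x)}(\theta)F(x)\,dx,\qquad\Psi_0=\Psi-\int\Psi .$$
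The integral in the statement equals $s\sum_{|v|^2=n}\Psi_0(\theta_v)$. We have $0\leq\Psi\leq|B|$. Also $\Psi$ vanishes near $0$ and $\frac12$, and has Lipschitz constant $O(H/s)$.

For $i\geq2$ let $d_i$ be the $N^{1/u}$-smooth part of $n_i$. Then $n_i/d_i$ is a product of at most $2u$ distinct split primes; choose a prime ideal $\fp_{i,l}$ above each. The angles of the points of norm $n_i$ are those elements
$$\Lambda+[\fb]+\sum_l\pm[\fp_{i,l}],\qquad{\rm N}\fb=d_i,$$
that lie in $G^0$. Moreover $Q_\epsilon(v)-n=b_i+(\epsilon n+\epsilon b_i)\cos2\pi\theta_v$ for these points. Hence, once $d_2,\dots,d_k$ are given, $\Psi$ is determined by the integers $b_i$ and $x_0-n$, the real number $\epsilon n$, and the elements $[\fp_{i,l}]$.

Record these integers exactly, $\epsilon n$ to within $L^{-10}$, and the cells containing the $[\fp_{i,l}]$. There are at most $L^C$ possible records, with $C=C(k,u)$. If two tuples have the same $d_i$ and the same record, then the corresponding numbers $Q_\epsilon(v)-n$ differ by $O(L^{-9})$, and there are $O(L)$ of them. A point whose angle crosses the boundary of $\Theta$ contributes to neither function $F$. So the two functions $\Psi$ differ by $O(L^{-8})$. For each choice of the $d_i$ and each record that occurs with it, fix one representative $\widetilde\Psi_0$ of the corresponding functions $\Psi_0$.

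Let $e$ be the product of the primes in $(P,N^{1/u}]$ dividing $n$; it belongs to $\mathcal E$. Apply Corollary~\ref{bad}(ii) to $\widetilde\Psi_0/(1+|B|)$, with a value of $A$ to be chosen, and let $c'$ be the resulting exponent. If $e$ is not exceptional, then by (\ref{circle}) our integral is
$$\ll sL^{-c'}R(n)/h'+sr(n)L^{-8}\leq L^{\log2-c'+o(1)}\leq tL^{-c'/2}.$$

It remains to count the tuples for which $e$ is exceptional. The numbers $e,d_2,\dots,d_k$ have product at most $N^{1/2}$. Their pairwise common divisors are at most $L$, because the $n_i$ are distinct and within $2H$ of each other. So the number of $n\leq2N$ with $e\mid n$ and $d_i\mid n+b_i$ is $O(NL^{k^2}/(ed_2\cdots d_k))$. We sum over the exceptional $e$, then over the records, then over the $d_i$. The total is $O(NL^{k^2+k+C-A})$. The record and $n$ determine the block, so for large $A$ only $o(N/t)$ blocks are affected. \qed

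\begin{theorem}\label{near}
Let $x$ be uniformly distributed in $[0,N]$.

i) Suppose that (\ref{range}) holds. Then the numbers $(Q_\epsilon(v)-x)/s$, where $v$ runs over the points with angle in $(0,\frac12)$, converge in law to the Poisson process of intensity $\frac12$.

ii) Suppose that (\ref{range}) holds. There are sets of $\psi\in\R/\Z$, of measure $1-o(1)$, such that if $\Lambda$ is replaced by $e^{\pi i\psi}\Lambda$ then the numbers $(Q_\epsilon(v)-x)/s$, where $v$ runs over all points, converge in law to the Poisson process of intensity $1$.

iii) Suppose that $\limsup\kappa<0$. Then for either choice of $\Theta$ and every $w>0$, only $o(N/s)$ of the gaps between consecutive values up to $N$ exceed $ws$.
\end{theorem}

\proof We prove (i) and (ii) together. Put $\beta=s(\log L)/H$, so that $\beta r_0\log L\to0$. By Proposition~\ref{twins}, only $o(N/s)$ points with norm in $\NN$ have a companion of the same norm with $\|\theta_v-\theta_{v'}\|\leq\beta$. In (ii) we need the same bound for companions with $\|\theta_v+\theta_{v'}\|\leq\beta$. The rotation adds $2\psi$ to $\theta_v+\theta_{v'}$, so the number of such pairs has mean $O(\beta r_0N/s)$ over $\psi$. It is therefore $o(N/s)$ on a set of measure $1-o(1)$, and we take $\psi$ in this set.

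Fix $B$ and $\rho$ as above. If $Z_n(x)\geq2$, each point counted has a companion of one of these two kinds, and of the first kind when $\Theta=(0,\frac12)$. A point is counted for a set of $x$ of measure at most $s|B|$. Hence
\begin{equation}\label{simple}
\sum_I\int_I\ \sum_{n\in\NN\ {\rm near}\ I}(Z_n-Z_n')\,dx=o(N).
\end{equation}

Since $\#\NN\leq NL^{-\log2+o(1)}$ and $\kappa\to0$, all but $o(N/t)$ blocks have at most $L^{o(1)}$ elements of $\NN$ near them. So for fixed $u$, and for all but $o(N/t)$ blocks, the absolute values of the integrals in Proposition~\ref{indep} add up to at most $t/\log L$ for each $k\leq\sqrt u/2$. This remains true if $u\to\infty$ sufficiently slowly, and we choose such a $u$. Then $\sum_{n\in\NN(u)}r(n)\sim2N/s$. From now on all norms are taken in $\NN(u)$.

We next determine the intensity. For $-t<m\leq2N$ let $S(m)=\sum_{m<n\leq m+t}r(n)$. Then $\sum_mS(m)\sim2Nt/s$, and
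$$\sum_mS(m)^2=\sum_{n,n'}r(n)r(n')(t-|n-n'|)_+\leq(1+o(1))\frac{2Nt^2}{s^2}.$$
Here the terms with $n\neq n'$ are bounded by integrating Proposition~\ref{pairs}, using $t/s\geq L^{4\eta}$. The terms with $n=n'$ are negligible because $r_0=o(t/s)$. It follows that $\sum_m|S(m)-t/s|=o(Nt/s)$. For all but $o(N/t)$ blocks, the part of this sum with $|m-x_0|\leq2H$ is thus $o(Ht/s)$. The right side of (\ref{length}) is $O(s/H)$, and it changes by a factor $1+o(1)$ when $n$ changes by $t$. So on these blocks we have, uniformly,
\begin{equation}\label{mean}
\sum_{n\ {\rm near}\ I}Y_n(x)=\xi+o(1),\qquad\xi=|\Theta|\,|B|\,\frac2\pi\arcsin(1-\rho).
\end{equation}
Also each $Y_n$ is $O(r_0s/H)=o(1)$.

Let $\E$ now denote the average over the union of the blocks that have not been excluded. On each block put $Z=\sum Z_n$ and $Z'=\sum Z'_n$, the sums being over $n$ near that block. Write $(z)_k=z(z-1)\cdots(z-k+1)$, and let
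$$W_k=\sum_{n_1,\dots,n_k\ {\rm distinct}}Z_{n_1}Z'_{n_2}\cdots Z'_{n_k}=Z\,(Z'-1)_{k-1}.$$
By the choice of $u$, replacing $Z_{n_1}$ by $Y_{n_1}$ changes $\E W_k$ by $o(1)$. Summing over $n_1$ by means of (\ref{mean}) then gives
$$\E W_k=(\xi+o(1))\,\E(Z')_{k-1}+o(1).$$
Since $(Z')_k\leq W_k$, it follows by induction that $\E W_k$ is bounded for each $k$. For any $T>k$, separating the cases $Z'\leq T$ and $Z'>T$, we get
$$0\leq W_k-(Z')_k\leq T^k(Z-Z')+\frac{W_{k+1}}{T-k}.$$
By (\ref{simple}), and as $T$ is arbitrary, $\E W_k-\E(Z')_k\to0$. Hence $\E(Z')_k\to\xi^k$ for every $k$, and $Z'$ converges in law to a Poisson variable of mean $\xi$.

Let $Z^*(x)$ be the number of all points with angle in $\Theta$ and $Q_\epsilon(v)\in x+sB$. Then $Z^*\geq Z'$. The retained blocks fill all but $o(N)$ of $[\rho N,N]$, so by (\ref{convex}) we have $\E Z^*\leq|\Theta||B|+o(1)$. Thus $Z^*\neq Z'$ on a proportion at most $|\Theta||B|-\xi+o(1)$ of the union of these blocks. Letting $\rho\to0$, we find that for $x$ uniform in $[0,N]$ the law of $Z^*$ tends to the Poisson law of mean $|\Theta||B|$. The mean of $Z^*$ also tends to $|\Theta||B|$. By Kallenberg's criterion \cite[Proposition 16.17]{K}, convergence of the means and of the void probabilities on finite unions of intervals to those of a Poisson process implies convergence to that process. This proves (i) and (ii).

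For (iii), all but $o(N/s)$ of the values up to $N$ lie within $2H$ of an element of $\NN$. By the bound for $\#\NN$, these neighbourhoods form $o(N/s)$ disjoint intervals of total length $o(N)$. The gaps with both ends in the same interval have total length $o(N)$, and there are $o(N/s)$ other gaps. This proves (iii). \qed

\section{Values of quadratic forms -- the general case}

\noindent{\it Proof of Theorem~\ref{main}}: Fix $\gamma$ with $1/\tau<\gamma<\log2$, and drop the index $i$. Let $\Lambda=\sqrt q\,\Z+\sqrt{-a}\,\Z$. On it $|v|^2=qx^2+ay^2$, a primitive form with $D=4aq$. We have
$$x^2+\alpha y^2=\frac{a+q\alpha}{2aq}\Big(|v|^2+\frac{a-q\alpha}{a+q\alpha}\,{\rm Re}\,v^2\Big).$$
After interchanging the two axes if necessary, our form is therefore a multiple of $Q_\epsilon$, with $\epsilon=\delta/(a+q\alpha)\asymp\delta/q$. The pairs $x,y\geq1$ correspond to the points with angle in $(0,\frac12)$. The $\lambda_j$ are the values of $Q_\epsilon/(2s\sqrt{1-\epsilon^2})$, so $N$ corresponds to $X=N/(2s\sqrt{1-\epsilon^2})$, and $\epsilon N\asymp\delta X$.

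For (i) put $\kappa=\kappa_0(1/\epsilon)$, and choose $N>1/\epsilon$ with $\epsilon N=(\log N)^{\log2+\kappa}$. Then (\ref{range}) holds. Also $L\sim\log\delta^{-1}\geq q^\tau/2$, so $D\leq L^{2\gamma}$ for large $q$. By Theorem~\ref{near}(i), $\{\lambda_j\}$ is Poissonian along the corresponding values of $X$, and these have the stated size.

The probability that $(x,x+w]$ contains no $\lambda_j$ equals
$$\frac1X\sum_{\lambda_j\leq X}(\lambda_{j+1}-\lambda_j-w)_++o(1).$$
These convex functions of $w$ tend to $e^{-w}$. Hence their right derivatives tend to $-e^{-w}$, which is (\ref{gaps}).

In (ii) we again have $L\sim\log\delta^{-1}$, and now $\kappa\to\sigma-\log2<0$. So Theorem~\ref{near}(iii) applies. \qed

\medskip
Finally we consider all flat tori. For a positive definite form $Q$ we list the values at the nonzero vectors of $\Z^2$ taken up to sign, and normalize them to have mean spacing~$1$.

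\begin{corollary}\label{tori}
The positive definite binary quadratic forms whose values are Poissonian along some sequence constitute a residual set.
\end{corollary}

\proof Fix a metric for weak convergence of the laws of point processes on $\R$. Let $U_k$ be the set of forms for which there is $X>k$ such that the law of $\{\lambda_j-x\}$, with $x$ uniform in $[0,X]$, is at distance less than $1/k$ from the Poisson law. For fixed $X$ this law depends continuously on the form, so $U_k$ is open. It is also invariant under scaling. Apply Theorem~\ref{near}(ii) to a fixed $\Lambda$, with $N\to\infty$ and $\kappa=\kappa_0(N)$. This shows that every primitive integral form with $D>4$ lies in the closure of $U_k$. The multiples of these forms are dense, so $U_k$ is dense. Every form in $\bigcap_kU_k$ has the required property. \qed

\begin{thebibliography}{99}
\bibitem{ABR} C. Aistleitner, V. Blomer and M. Radziwi\l\l, Triple correlation and long gaps in the spectrum of flat tori, arXiv:1809.07881.
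\bibitem{BT} M. V. Berry and M. Tabor, Level clustering in the regular spectrum, Proc. Roy. Soc. London A 356 (1977), 375--394.
\bibitem{CD} M. Choudhuri and S. G. Dani, On values of binary quadratic forms at integer points, arXiv:1404.5163.
\bibitem{CK} R. D. Connors and J. P. Keating, Two-point spectral correlations for the square billiard, J. Phys. A 30 (1997), 1817--1830.
\bibitem{C} D. A. Cox, {\it Primes of the form $x^2+ny^2$}, Wiley, 1989.
\bibitem{E} P. Erd\H os, On a lemma of Littlewood and Offord, Bull. Amer. Math. Soc. 51 (1945), 898--902.
\bibitem{EH} P. Erd\H os and R. R. Hall, On the angular distribution of Gaussian integers with fixed norm, Discrete Math. 200 (1999), 87--94.
\bibitem{ER} P. Erd\H os and A. R\'enyi, Probabilistic methods in group theory, J. Analyse Math. 14 (1965), 127--138.
\bibitem{EMM} A. Eskin, G. Margulis and S. Mozes, Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular 2-tori, Ann. of Math. 161 (2005), 679--725.
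\bibitem{GS} B. Green and K. Soundararajan, Covering integers by $x^2+dy^2$, J. Inst. Math. Jussieu 24 (2025), 847--889.
\bibitem{IK} H. Iwaniec and E. Kowalski, {\it Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{K} O. Kallenberg, {\it Foundations of modern probability}, 2nd ed., Springer, 2002.
\bibitem{KMW} W. Kim, J. Marklof and M. Welsh, Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for 3-tori, arXiv:2601.03209.
\bibitem{Ma} P. Major, Poisson law for the number of lattice points in a random strip with finite area, Probab. Theory Related Fields 92 (1992), 423--464.
\bibitem{RSZ} Z. Rudnick, P. Sarnak and A. Zaharescu, The distribution of spacings between the fractional parts of $n^2\alpha$, Invent. Math. 145 (2001), 37--57.
\bibitem{S} P. Sarnak, Values at integers of binary quadratic forms, in {\it Harmonic analysis and number theory}, CMS Conf. Proc. 21 (1997), 181--203.
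\bibitem{Si} Ya. G. Sinai, Poisson distribution in a geometric problem, Adv. Soviet Math. 3 (1991), 199--214.
\end{thebibliography}
\end{document}
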